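\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\heat}{(\partial_t-\Delta)}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\step}[2]{\medskip\noindent\textsc{Step} #1: \emph{#2.}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ass}[thm]{Assumption}

\title{Explosion of focusing singular stochastic heat equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the rate at which solutions of the renormalised equation
$\heat u=u^p+\xi$ explode, where $\xi$ is space-time white noise on a torus.
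The result holds in the whole subcritical range, which includes the dynamical
$\Phi^3_d$ model for $d\le5$ and the dynamical $\Phi^4_3$ model with the wrong
sign. Almost surely the solution explodes in finite time, with the rate and the
constant of the ODE $\dot y=y^p$. The explosion times of the renormalised smooth
approximations converge to that of the limit.

The proof rests on an a priori bound which is uniform in the initial condition
and in the regularisation. For even $p$ this bound holds pathwise. For odd $p$
it is false without noise, and we show that the noise restores it with high
probability.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the equation
\begin{equation}\label{spde}
\heat u=F(u)+\xi
\end{equation}
on $\R_+\times\T^d$, where $\xi$ is space-time white noise and $F(u)=u^p+\dots$
is a monic real polynomial of degree $p\ge2$. We assume throughout that
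\begin{equation}\label{sub}
d\ge2,\qquad (d-2)(p-1)<4 .
\end{equation}
The first condition means that solutions are distributions, so that \eqref{spde}
has to be renormalised. The second is subcriticality. It allows any $p$ for
$d=2$, $p\le4$ for $d=3$, and $p=2$ for $d=4,5$. The theory of regularity
structures \cite{Hai,BHZ,CH,BCCH} provides a solution $u=\psi+v$ up to a random
time $T$. Here $\psi$ is an explicit stationary distribution and $v$ is a
continuous function. We ask what happens at time $T$.

\medskip

Set $\beta=\frac1{p-1}$ and $\kappa=\beta^\beta$. The positive solutions of
$\dot y=y^p$ are the functions $\kappa(T-t)^{-\beta}$. For the deterministic
heat equation with non-linearity $|u|^{p-1}u$, the second condition in
\eqref{sub} says that $p$ lies below the Sobolev exponent. In this range every
blow-up is of \emph{type I}, that is, it has the rate $(T-t)^{-\beta}$. This is
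due to Giga and Kohn \cite{GK2} for positive solutions and to Giga, Matsui and
Sasayama \cite{GMS} in general; see \cite{MTZ} for non-convex domains. Merle and
Zaag \cite{MZ} showed that large values of such solutions follow the ODE.

Much less is known in the presence of white noise. In one space dimension, where
no renormalisation is needed, Fern\'andez Bonder and Groisman \cite{FBG} proved
almost sure explosion, and the small noise behaviour of the explosion time is
studied in \cite{GSS}. For explosion criteria with multiplicative noise see
\cite{Mue,SZ}. For singular equations with polynomial non-linearity, the
analysis of large solutions has concentrated on the damping sign
\cite{MourratWeber,MW2,CMW,CG}. With the opposite sign explosion is expected,
as stated for instance in the introduction of \cite{MW2}. To our knowledge its
rate has not been determined in any of the cases \eqref{sub}. The deterministic
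theory does not apply directly: $u$ has infinite energy, and the smooth
approximations contain counterterms which diverge.

\medskip

Our main result, Theorem~\ref{main}, states that almost surely $T<\infty$ and
\begin{equation}\label{pre}
\lim_{t\uparrow T}\,(T-t)^{\beta}\,\|v(t)\|=\kappa ,
\end{equation}
where $\|\cdot\|$ is the supremum norm. Moreover there is a point around which
the rescaled solution converges to a solution of the ODE. Thus the
renormalisation changes neither the exponent nor the constant.

We also identify $T$. The local theory only shows that the explosion times
$T_\eps$ of the renormalised smooth equations satisfy $\liminf T_\eps\ge T$. It
leaves open that the approximations become large near $T$ and then recover. We
prove that $T_\eps\to T$ in probability.

\medskip

Both statements follow from an a priori bound, Theorem~\ref{apriori}. On a time
interval of unit length it takes the form
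\begin{equation}\label{pre2}
\|v(t)\|\le C\max\{t^{-b},(T-t)^{-b}\},
\end{equation}
where the random constant $C$ is tight, uniformly in the initial condition and
in the regularisation. For even $p$ one can take $b=\beta$, and $C$ depends only
on the size of the noise. This extends the universal bounds of \cite{PQS,Qui}.
For odd $p$ the noiseless equation has arbitrarily large stationary solutions,
so \eqref{pre2} fails for every $b$. With noise it holds if and only if
$b>\beta$.

\medskip

A solution of size $M$ evolves on the time scale $M^{1-p}$, and on this scale
the noise is a perturbation of relative size $M^{-\delta}$. We may therefore
replace $v$ by a smooth function which solves the deterministic equation up to a
small error. Regularisation on a scale that depends on the solution is a
technique of Moinat and Weber \cite{MW1,MW2}, and the reduction of large fields
to small noise was developed by Chevyrev and Gubinelli \cite{CG}. In those works
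the damping term absorbs the errors. Here they could accumulate if the solution
stayed near size $M$ for many time steps. We call such an episode a
\emph{plateau}.

For even $p$, plateaus are excluded by a Liouville theorem. For odd $p$ we prove
that every plateau is unstable: over $N$ time steps it amplifies positive
perturbations by a factor $\exp(N^c)$. We then add a constant $\lambda$ to the
noise. The solution increases with $\lambda$, so it can be this sensitive only
for a very small set of $\lambda$, and the Cameron--Martin theorem turns this
into a bound on probabilities. Ordered families have been used to exclude
non-generic singularities of deterministic equations in \cite{MM,FRS,CCMS}. Our
argument needs the comparison principle and is limited to scalar equations. We
do not determine the number of explosion points or the finer shape of the
singularity.

\medskip

Section~\ref{sec:det} collects what we need about the deterministic equation.
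Section~\ref{sec:main} contains the precise statements. The instability of
plateaus is proved in Section~\ref{sec:energy}, the a priori bound in
Section~\ref{sec:apriori} and the main result in Section~\ref{sec:proof}.
Section~\ref{sec:opt} shows that the exponents in \eqref{pre2} are optimal.
Regularity structures are used only in Appendix~\ref{app}.

\section{The deterministic case}\label{sec:det}

Consider a smooth solution, periodic in space, of
\begin{equation}\label{det}
\heat U=U^p+g .
\end{equation}
The equation is preserved by the scaling
\begin{equation}\label{scale}
U\mapsto r^{2\beta}U(r^2t,rx),\qquad g\mapsto r^{2\beta+2}g(r^2t,rx).
\end{equation}
By \emph{rescaling to height one} a function of size $M$ we mean applying
\eqref{scale} with $r^{2\beta}=M^{-1}$, that is $r^2=M^{1-p}$.

Given a centre $z_0=(t_0,x_0)$, the similarity variables of \cite{GK1} are
$t=t_0-e^{-\sigma}$, $x=x_0+e^{-\sigma/2}y$ and
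\[
w(\sigma,y)=e^{-\beta\sigma}U(t,x),\qquad G(\sigma,y)=e^{-(\beta+1)\sigma}g(t,x).
\]
They transform \eqref{det} into
\begin{equation}\label{sim}
w_\sigma=\Delta w-\tfrac12y\cdot\nabla w-\beta w+w^p+G .
\end{equation}
Let $\mu(dy)=(4\pi)^{-d/2}e^{-|y|^2/4}dy$. The Giga--Kohn energy
\[
E_{z_0}(t)=\int\Big(\frac12|\nabla w|^2+\frac\beta2w^2-\frac{w^{p+1}}{p+1}\Big)(\sigma,y)\,\mu(dy)
\]
is invariant under \eqref{scale}. Multiplying \eqref{sim} by $w_\sigma$ gives
\begin{equation}\label{mono}
\frac{d}{d\sigma}E_{z_0}\le-\frac12\int w_\sigma^2\,d\mu+\frac12\|G(\sigma)\|^2 .
\end{equation}
With $P_t=e^{t\Delta}$ we also have, for odd $p$,
\begin{equation}\label{Eup}
E_{z_0}(t)\le(t_0-t)^{2\beta}\,P_{t_0-t}\big[(t_0-t)|\nabla U(t)|^2+U(t)^2\big](x_0).
\end{equation}

We use two Liouville theorems. They require no periodicity.

\begin{thm}\label{liou}
Let $p>1$ and $(d-2)p<d+2$.
\begin{enumerate}
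\item \cite[Theorem 1]{Qui} The equation $\heat U=U^p$ has no positive classical
solution on $\R\times\R^d$.
\item \cite[Theorem 1]{MZ} The bounded solutions on $\R\times\R^d$ of
$w_\sigma=\Delta w-\frac12y\cdot\nabla w-\beta w+|w|^{p-1}w$ are $0$,
$\pm\kappa$ and $\pm\kappa(1+e^{\sigma-\sigma_0})^{-\beta}$, $\sigma_0\in\R$.
\end{enumerate}
\end{thm}

Let $p$ be even. A solution of $\heat U=U^p$ which is bounded on
$(-\infty,t]\times\R^d$ is non-negative there. Indeed, comparison with the ODE
started at time $t-n$ gives $U(t)\ge-\kappa n^{-\beta}$ for every $n$. By (1) and
the strong maximum principle, the only bounded solution on $\R\times\R^d$ is
$0$. It also follows that, for both parities of $p$, part (2) applies to the
bounded solutions of \eqref{sim} with $G=0$.

Let $p$ be odd. Then $Q''+Q^p=0$ has a non-zero solution of period one, and
\begin{equation}\label{Qk}
a_n(x)=n^{2\beta}Q(nx_1),\qquad n\in\mathbb N,
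\end{equation}
are stationary solutions on $\T^d$ of arbitrarily large size. They are linearly
unstable, because $\int pQ^{p-1}Q^2-(Q')^2=(p-1)\int Q^{p+1}>0$.
Section~\ref{sec:energy} extends this instability to time-dependent solutions.

\section{Setting and main result}\label{sec:main}

Let $\xi$ be white noise on $\R\times\T^d$, where $\T=\R/\mathbb Z$, and let
$\mathcal F_t$ be generated by $\xi$ up to time $t$. Fix a smooth probability
density $\rho$, supported in the unit ball and even in each space variable. For
$\eps\in(0,1]$ put $\rho_\eps(t,x)=\eps^{-d-2}\rho(t/\eps^2,x/\eps)$. The
renormalised equation, with an additional smooth forcing $h=h(t)$, is
\begin{equation}\label{ren}
\heat u=F_\eps(u)+\rho_\eps*\xi+h .
\end{equation}
Here $F_\eps-F$ is the BPHZ counterterm, a polynomial of degree less than $p$.

The local theory, recalled in Appendix~\ref{app}, supplies for $\eps\in[0,1]$ a
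stationary field $\psi_\eps$ and random variables $Z_\eps(s)$, which measure the
size of the enhanced noise around the time interval $[s,s+2]$. For $\eps>0$ the
field $\psi_\eps$ is smooth, and we say that $v$ solves the \emph{remainder
equation with forcing $h$} if $\psi_\eps+v$ solves \eqref{ren}. For $\eps=0$
the remainder equation is the fixed point problem \eqref{fp}.

For $a\in C(\T^d)$, let $v_\eps$ be the maximal solution with $h=0$ and
$v_\eps(0)=a$, and let $T_\eps\in(0,\infty]$ be its time of existence. We omit
the index when $\eps=0$, and $u=\psi+v$ is the solution of \eqref{spde}. These
objects have the following properties.
\begin{enumerate}
\item[(P1)] The family $\{Z_\eps(s)\}_{\eps,s}$ is tight. The field $\psi$
belongs locally to the parabolic H\"older space $C^\alpha$ for some
$\alpha\in(-2\beta,0)$.
\item[(P2)] There is $A\ge1$ such that, for $\eps>0$, both $\psi_\eps(s)$ and
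$Z_\eps(s)$ depend only on the restriction of $\xi$ to $[s-A,s+A]$. Adding a
constant to $\xi$ on this interval does not change $\psi_\eps(s)$.
\item[(P3)] Every sequence $\eps\to0$ has a subsequence along which, almost
surely, $\liminf T_\eps\ge T$ and $v_\eps\to v$ locally uniformly on
$[0,T)\times\T^d$.
\end{enumerate}

\begin{thm}\label{main}
Assume \eqref{sub} and let $a\in C(\T^d)$.
\begin{enumerate}
\item There are $c,C>0$, independent of $a$, such that $\P(T>t)\le Ce^{-ct}$.
\item $T_\eps\to T$ in probability as $\eps\to0$.
\item Almost surely $(T-t)^\beta\|v(t)\|\to\kappa$ as $t\uparrow T$, and there
are a point $x_*\in\T^d$ and a sign, positive for even $p$, such that
\begin{equation}\label{profile}
\lim_{r\downarrow0}r^{2\beta}v(T+r^2t,x_*+rx)=\pm\kappa|t|^{-\beta}
\end{equation}
locally uniformly on $(-\infty,0)\times\R^d$.
\end{enumerate}
\end{thm}

Since $\alpha>-2\beta$, the field $\psi$ disappears under this scaling. Hence
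\eqref{profile} also holds for $u$, in the sense of distributions.

To state the a priori bound, define for $s\ge0$ and $b>0$
\[
\cN^b_\eps(s,a)=\sup_{s<t<\min\{T_\eps,s+2\}}\min\{t-s,\,T_\eps-t,\,s+2-t\}^b\,\|v_\eps(t)\|,
\]
with $\sup\emptyset=0$. This quantity is non-increasing in $b$.

\begin{thm}\label{apriori}
Assume \eqref{sub}.
\begin{enumerate}
\item If $p$ is even and $Z_\eps(s)\le Z$, then $\cN_\eps^\beta(s,a)\le C(Z)$,
where $C(Z)$ does not depend on $\eps$, $s$ or $a$.
\item For every $p$ and every $b>\beta$,
\[
\lim_{L\to\infty}\ \sup_{\eps\in[0,1],\ s\ge0,\ a\in C(\T^d)}\P\big(\cN^b_\eps(s,a)>L\big)=0 .
\]
\end{enumerate}
\end{thm}

Besides (P1)--(P3), we use the local theory only through the next proposition,
which is proved in Appendix~\ref{app}.

\begin{prop}\label{local}
There is $\delta\in(0,1)$, and for each $Z$ there are $\tau\in(0,1]$ and
$M_0\ge1$, with the following property. Let $\eps\in[0,1]$, $Z_\eps(s)\le Z$,
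$t_0\in[s,s+2]$, $M\ge M_0$, $\|a\|\le M$ and $\|h\|\le M^p$. Then the solution
of the remainder equation with $v(t_0)=a$ exists on $[t_0,t_0+\tau M^{1-p}]$.
On this interval $\|v\|\le2M$ and
\begin{equation}\label{mild}
v(t)=P_{t-t_0}a+\int_{t_0}^tP_{t-r}(v^p+h)(r)\,dr+e(t),\qquad\|e\|\le M^{1-\delta}.
\end{equation}
The errors for two such pairs $(a,h)$ and $(\tilde a,\tilde h)$ satisfy
\begin{equation}\label{lip}
\|e-\tilde e\|\le M^{-\delta}\big(\|a-\tilde a\|+M^{1-p}\|h-\tilde h\|\big).
\end{equation}
\end{prop}

We take $\tau$ so small that the solution of \eqref{det} with $g=h$ and the same
initial datum is also bounded by $2M$. By Gronwall's lemma it differs from $v$
by at most $CM^{1-\delta}$.

\section{Energy estimates}\label{sec:energy}

\subsection{Assumptions and statements}

This section is deterministic. We put
\[
\nu=2+4\beta-d,\qquad k=(\nu+2)/\nu^2 .
\]
Note that $\nu>0$ by \eqref{sub}.

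\begin{ass}\label{ass}
The degree $p$ is odd, $R\ge1$ and $t_1\le-R^2$. The function $U$ is a smooth,
spatially periodic solution of \eqref{det} on $[t_1,R^2]\times\R^d$. For some
$c_*\in(0,1]$ we have $|U(0,x)|\ge c_*$ whenever $|x|\le c_*$.
\end{ass}

In this section the constants hidden in $\lesssim$ depend only on $d$, $p$ and
$c_*$, and in particular not on the period. The first lemma says that a solution
which lives long needs a large energy. It is a quantitative form of the type I
estimates in \cite{GK2,GMS}.

\begin{lem}\label{conc}
Let Assumption~\ref{ass} hold and let $\Lambda\ge1$. Suppose that for all
$t_0\in[1,R^2]$
\[
E_{(t_0,0)}(t_1)\le\Lambda,\qquad\int_{t_1}^{t_0}(t_0-t)^{2\beta+1}\|g(t)\|^2dt\le\Lambda .
\]
Then $R\lesssim\Lambda^k$.
\end{lem}

The second lemma gives the instability. It has no hypothesis on the energy.

\begin{lem}\label{instab}
Let Assumption~\ref{ass} hold with $t_1=-3R^2$ and $\|g\|\le R^{-2\beta-2}$. Let
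\begin{equation}\label{lin}
\heat W=pU^{p-1}W,\qquad W(-3R^2)=1,
\end{equation}
and put $L=1+\sup_{t\le0}\log\|W(t)\|$. Then $R\lesssim L^{4k}$.
\end{lem}

\subsection{Proof of Lemma~\ref{conc}}

Let $r\in[1,R]$ and use similarity variables centred at $(r^2,0)$. The second
hypothesis says that $\int\|G\|^2d\sigma\le\Lambda$. Since $U$ is smooth up to
time $r^2$, the energy $E$ tends to $0$ as $\sigma\to\infty$. Thus \eqref{mono}
gives, from time $t_1$ on,
\[
E\le2\Lambda,\qquad\iint w_\sigma^2\,d\mu\,d\sigma\le3\Lambda .
\]
Multiplying \eqref{sim} by $w$ we find
\[
\frac{p-1}{p+1}\int w^{p+1}d\mu=2E+\int w\,(w_\sigma-G)\,d\mu .
\]
Young's inequality, $w^2\le1+w^{p+1}$ and the definition of $E$ now yield
\[
\int\big(w^{p+1}+w^2+|\nabla w|^2\big)d\mu\lesssim\Lambda+\int w_\sigma^2\,d\mu+\|G\|^2 .
\]
The cylinder $\mathcal C_r=(-r^2,0)\times\{|x|\le r\}$ is mapped into the set
$|y|\le1$, $r^2<e^{-\sigma}<2r^2$. We have
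$U_t=e^{(\beta+1)\sigma}(w_\sigma+\beta w+\frac12y\cdot\nabla w)$ and
$2\beta(p+1)=\nu+d$. Returning to the original variables, we obtain
\begin{equation}\label{morrey}
\iint_{\mathcal C_r}U^{p+1}\lesssim\Lambda r^{2-\nu},\qquad
\iint_{\mathcal C_r}U_t^2\lesssim\Lambda r^{-\nu}\qquad(1\le r\le R).
\end{equation}

Now take $r=(C_1\Lambda)^{1/\nu}$ with $C_1$ large, and suppose that
$R\ge C_2\Lambda^k$ with $C_2$ large depending on $C_1$. Then $r\le R$. The
second bound in \eqref{morrey}, at radius $R$, shows that for $t\in(-r^2,0)$
\[
\int_{|x|\le c_*}|U(t)-U(0)|^2\lesssim r^2\Lambda R^{-\nu}\le C_1^{2/\nu}C_2^{-\nu}.
\]
Hence $\int_{|x|\le c_*}U(t)^2\gtrsim1$ for all these $t$, and so
$\iint_{\mathcal C_r}U^{p+1}\gtrsim r^2$. The first bound in \eqref{morrey}
then gives $r^2\lesssim r^2/C_1$, which is false for large $C_1$. \qed

\subsection{Proof of Lemma~\ref{instab}}

We rescale by \eqref{scale} with $r=R$. The time interval becomes $[-3,1]$, we
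have $\|g\|\le1$, and $L$ is unchanged. The function $\varphi=\log W$ takes
values in $[0,L]$ for $t\le0$ and solves
$\varphi_t=\Delta\varphi+|\nabla\varphi|^2+pU^{p-1}$. For smooth $\zeta$ with
compact support in $(-3,0)\times\R^d$ it follows that
\begin{equation}\label{stab}
\begin{split}
p\iint U^{p-1}\zeta^2&=\iint-2\varphi\zeta\zeta_t+2\zeta\nabla\zeta\cdot\nabla\varphi-\zeta^2|\nabla\varphi|^2\\
&\le\iint|\nabla\zeta|^2+2L|\zeta\zeta_t| .
\end{split}
\end{equation}
As in the theory of stable elliptic solutions \cite{Far}, we test this
inequality with the solution itself. Fix $x_0\in\R^d$. Let $0\le\chi\le1$ be a
standard cut-off function supported in $(-3,0)\times\{|x-x_0|<2\}$ and equal to
$1$ on $[-2,-1]\times\{|x-x_0|\le1\}$. Put $\zeta=U\chi^2$ and
\[
I=\iint U^{p+1}\chi^4,\quad D=\iint|\nabla U|^2\chi^4,\quad
H=\iint U_t^2\chi^6,\quad J=1+\iint U^2\chi^2 .
\]
Multiplying \eqref{det} by $U\chi^4$ gives
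\[
\iint|\nabla\zeta|^2=I+\iint U^2\big(|\nabla(\chi^2)|^2+\chi^2\partial_t(\chi^2)\big)+gU\chi^4\le I+CJ ,
\]
and therefore $D\lesssim I+J$. Multiplying \eqref{det} by $U_t\chi^6$ gives
\[
H=\iint\Big(\frac{|\nabla U|^2}2-\frac{U^{p+1}}{p+1}\Big)\partial_t(\chi^6)-U_t\nabla U\cdot\nabla(\chi^6)+gU_t\chi^6 ,
\]
and therefore $H\lesssim I+D+1\lesssim I+J$. Inserting these bounds into
\eqref{stab}, we get
\[
(p-1)I\lesssim LJ+L\sqrt{JH}\lesssim LJ+L\sqrt{JI},
\]
so $I\lesssim L^2J$. Since $p\ge3$ we have $U^4\le1+U^{p+1}$, and the
Cauchy--Schwarz inequality gives $J\lesssim(1+I)^{1/2}$. We conclude that
$I+J+D\lesssim L^4$.

This bound is uniform in $x_0$. Summing over a lattice of points $x_0$, we find
a time $t_1'\in[-2,-1]$ such that
\[
\int\big(|\nabla U|^2+U^2\big)(t_1',x)\,e^{-|x|^2/12}dx\lesssim L^4 .
\]
By \eqref{Eup}, $E_{(t_0,0)}(t_1')\lesssim L^4$ for all $t_0\in[0,1]$. Both
quantities in Lemma~\ref{conc} are scale invariant. After undoing the scaling,
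that lemma applies with initial time $R^2t_1'$ and $\Lambda\lesssim L^4$. \qed

\section{Proof of the a priori bound}\label{sec:apriori}

We fix $s$ and a realisation with $Z_\eps(s)\le Z$, and work within the time
interval $[s,s+2]$. Constants may depend on $Z$, but not on $\eps$, $s$ or the
solution. Probability enters only in the last step.

\subsection{Regularisation}

\begin{lem}\label{reg}
Let $v$ solve the remainder equation on $[t_0,t_1)$ with $\|h\|\le1$, and let
$\|v(t)\|\le M(t)$. Assume that $M\ge M_0$ is continuous and non-decreasing, and
that $M(t')\le2M(t)$ for $t'\le t+M(t)^{1-p}$. Then there is a smooth solution
$(U,g)$ of \eqref{det} on $[t_0+M(t_0)^{1-p},t_1)$ such that, at each time,
\[
\|U-v\|\lesssim M^{1-\delta},\qquad\|g\|\lesssim M^{p-\delta},\qquad
\|\nabla^jU\|\lesssim M^{1+j(p-1)/2}\quad(j\le2).
\]
\end{lem}

\begin{proof}
Put $r_0=t_0$ and $r_{i+1}=r_i+\frac\tau3M(r_i)^{1-p}$. Let $U_i$ solve
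$\heat U_i=U_i^p$ with $U_i(r_i)=v(r_i)$. On $[r_i,r_{i+3}]$ the function $M$
varies by at most a factor $2$, and $\|U_i-v\|\lesssim M^{1-\delta}$ by
Proposition~\ref{local}. On $[r_{i+1},r_{i+3}]$ the function $U_i$ satisfies the
derivative bounds, by parabolic regularity. On $[r_{i+2},r_{i+3}]$ we set
$U=(1-\chi)U_i+\chi U_{i+1}$. Here $\chi(t)$ increases smoothly from $0$ to $1$,
is constant near the end points and satisfies $|\chi'|\lesssim M^{p-1}$. Then
\[
g=\chi'\,(U_{i+1}-U_i)+(1-\chi)U_i^p+\chi U_{i+1}^p-U^p ,
\]
which is bounded by $CM^{p-\delta}$.
\end{proof}

\subsection{Proof of Theorem~\ref{apriori}}

We say that $v$ has an \emph{$N$-plateau of height $M$ at time $t_*$} if it is
defined on the interval $|t-t_*|\le NM^{1-p}$, if $\|v\|\le M$ on this interval,
and if $\|v(t_*)\|\ge M/8$. We consider only $N\ge1$, heights
$M\in2^{\mathbb N}$ and times $t_*\in\tau M^{1-p}\mathbb Z$.

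\step{1}{Reduction to plateaus}
Let $\theta\in[0,\frac12]$, $N_0\ge1$ and $M_1\ge8M_0$. Let $v$ solve the
remainder equation on $(t_0,t_1)$ with $\|h\|\le1$. Suppose that it has no
$N_0M^\theta$-plateau of any height $M\ge M_1$. We claim that
\begin{equation}\label{doubling}
\|v(t)\|\le\max\Big\{M_1,\Big(\frac{8N_0}{\min\{t-t_0,t_1-t\}}\Big)^{\frac1{p-1-\theta}}\Big\}.
\end{equation}
We use the doubling argument of \cite{PQS}. Write $\ell(m)=N_0m^{1-p+\theta}$,
so that $\ell(2m)\le\ell(m)/\sqrt2$. If \eqref{doubling} fails at $t$, then
$m=\|v(t)\|>M_1$, and $t$ has distance more than $8\ell(m)$ from both end points.
If some $t'$ with $|t'-t|\le2\ell(m)$ satisfies $\|v(t')\|>2m$, we replace
$(t,m)$ by $(t',\|v(t')\|)$ and repeat. Since $2\sum_{j\ge0}2^{-j/2}<8$, all
times that we inspect lie in a compact subset of $(t_0,t_1)$. The procedure
therefore stops, at a pair $(t,m)$ with $\|v(t')\|\le2m$ for
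$|t'-t|\le2\ell(m)$.

Choose a dyadic $M\in[2m,4m)$ and a point $t_*\in(t-\tau M^{1-p},t]$ of the
grid. If $\|v(t_*)\|<M/8$, then Proposition~\ref{local} gives $m\le M/4$, which
is false. Since $\ell(M)+\tau M^{1-p}\le2\ell(m)$, we have found a plateau. This
contradiction proves \eqref{doubling}.

\step{2}{Even degree}
There are $N_0$ and $M_1$, depending only on $Z$, such that no solution has an
$N_0$-plateau of height $M\ge M_1$. Otherwise there is a sequence of
$N$-plateaus with $N\to\infty$ and $M\to\infty$. Apply Lemma~\ref{reg} with the
constant function $M$, move a maximum point of $|v(t_*)|$ to the origin, and
rescale to height one. The resulting functions $U$ are uniformly bounded together
with $\nabla U$, $\nabla^2U$ and $U_t$, and $g\to0$. A subsequence converges to
a bounded solution of $\heat U=U^p$ on $\R\times\R^d$ with $|U(0,0)|\ge1/8$. We
saw in Section~\ref{sec:det} that there is none.

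Now \eqref{doubling} with $\theta=0$ proves part (1). For even $p$, part (2)
follows by (P1). From now on $p$ is odd and $\eps>0$. The remainder equation is
then a classical scalar parabolic equation and obeys the comparison principle.

\step{3}{Ordered solutions separate on a plateau}
Fix $\theta\in(0,\delta/6)$ and let $M$ be large. Put
\[
N=M^\theta=4R^2,\qquad\eta=M^{-\delta},\qquad n=\lceil N^3\rceil,\qquad
\omega=\exp\big(-M^{\theta/(9k)}\big).
\]
Then $n\sqrt\eta\to0$ and $\eta R^{2\beta+2}\to0$ as $M\to\infty$. Let
$v\le\tilde v$ be solutions with constant forcings
$\lambda,\tilde\lambda\in[0,1]$, where $\tilde\lambda-\lambda\ge\omega$. Assume
that both have an $N$-plateau of height $M$ at $t_*$. We move $t_*$ to $0$ and
rescale to height one, keeping the names $v$ and $\tilde v$. The torus now has
side length $M^{(p-1)/2}$ and the forcings are multiplied by $M^{-p}$. In
Proposition~\ref{local} the time step becomes $\tau$ and the error factor
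becomes $\eta$. With $s_j=-3R^2(1-j/n)$, we claim that
\begin{equation}\label{sep}
\sum_{j=0}^n\int(\tilde v-v)(s_j,x)\,dx\gtrsim\eta^2N^{-d}.
\end{equation}

Let $U$ be the regularisation of $v$ from Lemma~\ref{reg}. It satisfies
$\|U-v\|+\|g\|\lesssim\eta$ and $\|U\|+\|\nabla U\|\lesssim1$. After a
translation in space, Assumption~\ref{ass} holds with $c_*=c_*(Z)$. By
Lemma~\ref{instab}, the solution $W$ of \eqref{lin} satisfies
\begin{equation}\label{growth}
1+\sup_{t\le0}\log\|W(t)\|\gtrsim M^{\theta/(8k)} .
\end{equation}
Each derivative $\partial_i\log W$ starts from $0$ and solves a drift-diffusion
equation with the bounded source $\partial_i(pU^{p-1})$. The maximum principle
gives
\begin{equation}\label{loglip}
\|\nabla\log W\|\lesssim N .
\end{equation}

We first bound $\tilde v-v$ from below at time $s_0$. The solution with forcing
$\tilde\lambda$ which agrees with $v$ at time $s_0-\tau$ stays between $v$ and
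$\tilde v$. Subtract \eqref{mild} for $v$ from \eqref{mild} for this solution.
Since $x\mapsto x^p$ is increasing, \eqref{lip} gives
\[
(\tilde v-v)(s_0)\ge(\tau-\eta)M^{-p}(\tilde\lambda-\lambda)\ge q_0:=\tfrac\tau2M^{-p}\omega .
\]

Next we show that, for $q>0$,
\begin{equation}\label{ind}
\left.\begin{gathered}(\tilde v-v)(s_j)\ge qW(s_j)\\ q\|W(s_j)\|\le\eta^2\end{gathered}\ \right\}
\ \Longrightarrow\ (\tilde v-v)(s_{j+1})\ge(1-C\sqrt\eta)\,qW(s_{j+1}).
\end{equation}
The error in \eqref{lip} is relative to a supremum norm, whereas \eqref{ind}
needs an error relative to the value at each point. We achieve this by
truncation. Fix $x$ and put
\[
m=\eta^{-1/2}qW(s_j,x)\le\eta,\qquad\phi=\min\{qW(s_j),m\}.
\]
Let $v+z$ be the solution with forcing $\lambda$ started at time $s_j$ from
$v(s_j)+\phi$. By comparison $0\le z\le\tilde v-v$. By \eqref{mild}, \eqref{lip}
and Gronwall's lemma, $\|z\|\lesssim m$ on $[s_j,s_{j+1}]$. Hence
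$(v+z)^p-v^p=pU^{p-1}z+O(\eta m)$, and a second application of the same
estimates gives
\[
z(s_{j+1})=S\phi+O(\eta m).
\]
Here $S$ is the solution operator of \eqref{lin} from $s_j$ to $s_{j+1}$. On
non-negative functions it lies between $P$ and $2P$, where $P=P_{s_{j+1}-s_j}$.
As $s_{j+1}-s_j\le N^{-2}$, the bound \eqref{loglip} implies
\[
S[W(s_j)^2](x)\lesssim W(s_j,x)^2,\qquad W(s_j,x)\lesssim W(s_{j+1},x).
\]
Using $\phi\ge qW(s_j)-q^2W(s_j)^2/m$, we obtain
\[
z(s_{j+1},x)\ge qW(s_{j+1},x)-\frac{Cq^2W(s_j,x)^2}{m}-C\eta m
\ge(1-C\sqrt\eta)\,qW(s_{j+1},x).
\]
This proves \eqref{ind}.

Between consecutive times $s_j$ the norm of $W$ grows by at most a factor $2$.
By \eqref{growth} and the choice of $\omega$, there is therefore a first index
$j\le n$ with $q_0\|W(s_j)\|>\eta^2$. We iterate \eqref{ind} up to this index.
Since $n\sqrt\eta$ is small, we get $(\tilde v-v)(s_j)\ge\frac12q_0W(s_j)$. By
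\eqref{loglip}, the right hand side is $\gtrsim\eta^2$ on a ball of radius
$1/N$. All terms in \eqref{sep} are non-negative, so the claim follows.

\step{4}{Counting}
Let $(v^\lambda)_{\lambda\in[0,1]}$ be solutions with constant forcing
$\lambda$. Their intervals of existence may differ. Assume that
$v^\lambda\le v^{\tilde\lambda}$ for $\lambda\le\tilde\lambda$ wherever both are
defined. Let $\mathcal A(M,t_*)$ be the set of $\lambda$ for which $v^\lambda$
has an $M^\theta$-plateau of height $M$ at $t_*$.

On this set consider, in the variables of Step 3, the function
$\lambda\mapsto\sum_j\int v^\lambda(s_j)\,dx$. It is non-decreasing, and its
absolute value is at most $(n+1)M^{d(p-1)/2}$. By \eqref{sep}, an
$\omega$-separated subset of $\mathcal A(M,t_*)$ has at most $M^C$ elements.
Thus $\mathcal A(M,t_*)$ is covered by $M^C$ intervals of length $2\omega$.
There are $\lesssim M^{p-1}$ choices of $t_*$. Hence, for large $M_1$, the union
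of all $\mathcal A(M,t_*)$ with $M\ge M_1$ has outer Lebesgue measure at most
\begin{equation}\label{count}
\sum_{M\ge M_1}M^{C}\exp\big(-M^{\theta/(9k)}\big)\le M_1^{-1}.
\end{equation}

\step{5}{Shifting the noise}
For $\eps>0$ all our objects are measurable functions of the distribution $\xi$.
By the Cameron--Martin theorem and the Cauchy--Schwarz inequality, for
$f\in L^2(\R\times\T^d)$ and any measurable set $\mathcal E$,
\begin{equation}\label{CM}
\begin{split}
\P(\xi\in\mathcal E)^2&\le e^{\|f\|_{L^2}^2}\,\P(\xi+f\in\mathcal E),\\
\P(\xi+f\in\mathcal E)^2&\le e^{\|f\|_{L^2}^2}\,\P(\xi\in\mathcal E).
\end{split}
\end{equation}
If $s\ge2A+1$, let $\chi(t)$ be the indicator function of
$[s-A-\frac12,s+A+3]$. Otherwise let it be the indicator function of
$[-A-1,3A+4]$. Let $v^\lambda$ be the function $v_\eps$ computed from the noise
$\xi+\lambda\chi$.

By (P2), neither $\psi_\eps(0)$ nor the restriction of $\psi_\eps$ to $[s,s+2]$
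depends on $\lambda$. The corresponding solutions of \eqref{ren} thus have the
same initial datum and ordered right hand sides. It follows that on $[s,s+2]$
the $v^\lambda$ are ordered, and that they solve the remainder equation for the
unshifted noise with forcing $\lambda$.

Choose $\theta$ so small that $(p-1-\theta)^{-1}\le b$. On the event
$Z_\eps(s)\le Z$, estimates \eqref{doubling} and \eqref{count}, with $N_0=1$ and
$M_1=L$ large, show that $\cN_\eps^b(s,a)\le L$ for the noise $\xi+\lambda\chi$,
except for a set of $\lambda\in[0,1]$ of measure at most $1/L$. Averaging
\eqref{CM} over $\lambda$, we obtain
\begin{equation}\label{tight}
\P\big(\cN^b_\eps(s,a)>L\big)^2\le C(A)\Big(\P(Z_\eps(s)>Z)+\frac1L\Big),\qquad L\ge L_0(Z,b).
\end{equation}
By (P1) this proves part (2) for $\eps>0$. The case $\eps=0$ follows from
Fatou's lemma, because $\cN^b_0\le\liminf\cN^b_\eps$ along the subsequences in
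(P3). \qed

\medskip

For $s\ge2A+1$ the shift vanishes before time $s-A-1$, and $Z_\eps(s)$ is
independent of $\mathcal F_{s-A-1}$. So for $\eps>0$ the bound \eqref{tight}
also holds conditionally on $\mathcal F_{s-A-1}$. By Step 2 this is true for
even $p$ as well.

\section{Proof of the main result}\label{sec:proof}

\step{1}{Explosion in finite time}
Let $\eps>0$ and $s\ge2A+2$, and write $\P_s$ for the probability conditioned on
$\mathcal F_{s-A-1}$. By the conditional form of \eqref{tight} there are $Z$ and
$L$, independent of $\eps$, $s$ and $a$, such that
\begin{equation}\label{half}
\P_s(T_\eps\le s+2)+\P_s(\mathcal E)\ge\tfrac12,
\end{equation}
where $\mathcal E=\{T_\eps>s+2,\ \|v_\eps(s+1)\|\le L,\ Z_\eps(s)\le Z\}$.

Let $\xi\in\mathcal E$ and $f=M^p\mathbf 1_{[s+1+\eps^2,s+3]}(t)$. Adding $f$ to
the noise amounts to solving the remainder equation for $\xi$ with forcing
$h=\rho_\eps*f\in[0,M^p]$. Call the solution $\tilde v$. It agrees with $v_\eps$
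up to time $s+1$. By \eqref{mild}, for a further time $\tau M^{1-p}$ it stays
within $C(L+M^{1-\delta})$ of the solution of $\dot y=y^p+h$, $y(s+1)=0$. At the
end of this time $y\ge\tau M-2\eps^2M^p$. If we take first $M$ large and then
$\eps$ small, we get $\tilde v\ge\tau M/2$ everywhere on $\T^d$.

Suppose that $\tilde v(t)\ge m\ge\tau M/2$ at some time $t\le s+2$. We compare
$\tilde v$ with the unforced solution started from the constant $m$. Unless
$\tilde v$ explodes earlier,
\[
\tilde v(t+\tau m^{1-p})\ge m+\tau m-Cm^{1-\delta}\ge(1+\tau/2)\,m .
\]
When we iterate this bound the time steps add up to at most $CM^{1-p}$. For
large $M$, the function $\tilde v$ therefore explodes before time $s+2$.

By \eqref{CM}, $\P_s(T_\eps\le s+2)\gtrsim\P_s(\mathcal E)^2$. With \eqref{half}
this gives $\P_s(T_\eps\le s+2)\ge c>0$. The event $\{T_\eps>s-A-2\}$ belongs to
$\mathcal F_{s-A-1}$, so
\[
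\P(T_\eps>s+2)\le(1-c)\,\P(T_\eps>s-A-2).
\]
Thus $T_\eps$ has exponential tails, uniformly in $a$ and in small $\eps$. Part
(1) of Theorem~\ref{main} follows from (P3) and Fatou's lemma.

By Proposition~\ref{local}, almost surely $\|v(t)\|\to\infty$ as $t\uparrow T$,
and for $t$ close to $T$
\begin{equation}\label{lower}
T-t\ge\tau\|v(t)\|^{1-p}.
\end{equation}

\step{2}{Convergence of the explosion times}
Fix an integer $s\ge0$, $r\in(0,1)$ and $b>\beta$. By (P3) and Step 1, it is
enough to show that the probability of
$\Omega_\eps=\{s<T\le s+1,\ T_\eps>T+r\}$ tends to $0$. On this event
\[
\cN_\eps^b(s,a)\ge\min\{t-s,r\}^b\,\|v_\eps(t)\|\qquad\text{for all }t\in(s,T).
\]
Since $\|v(t)\|\to\infty$ as $t\uparrow T$, property (P3) implies
$\P(\Omega_\eps\cap\{\cN_\eps^b(s,a)\le L\})\to0$ for every $L$. Letting
$L\to\infty$ and using Theorem~\ref{apriori} proves part (2).

\step{3}{The type I bound}
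From now on $\eps=0$, and constants may depend on the realisation. We claim that
\begin{equation}\label{typeI}
\|v(t)\|\lesssim(T-t)^{-\beta}\qquad\text{for $t$ close to $T$.}
\end{equation}
For even $p$ this is Theorem~\ref{apriori}(1). Let $p$ be odd, and choose
$b>\beta$ so close to $\beta$ that
\[
b(p-\delta)<\beta p=\beta+1,\qquad b(1-\delta)<\beta .
\]
Theorem~\ref{apriori}(2), with an exponent between $\beta$ and $b$, shows that
almost surely $\|v(t)\|\le(T-t)^{-b}$ near $T$. Lemma~\ref{reg} with
$M(t)=(T-t)^{-b}$ yields $(U,g)$ on some interval $[t_1,T)$. Fix
$t_2\in(t_1,T)$. For all $t_0\in[t_2,T)$,
\[
\int_{t_1}^{t_0}(t_0-t)^{2\beta+1}\|g(t)\|^2dt\lesssim\int_{t_1}^T(T-t)^{2\beta+1-2b(p-\delta)}dt<\infty .
\]
By \eqref{Eup}, $E_{(t_0,x_0)}(t_1)$ is also bounded above, uniformly in
$t_0\in[t_2,T)$ and $x_0$. Let $\Lambda\ge1$ be a common bound for both
quantities.

Suppose that the restriction of $v$ to $(t_2,T)$ has an $N$-plateau of large
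height $M$ at $t_*$. Lemma~\ref{reg} with the constant function $M$ shows that
$|v(t_*)|\ge M/10$ on a ball of radius $cM^{(1-p)/2}$, where $c$ does not depend
on $N$ or $M$. Since $T-t_*\ge M^{1-p}$, we also have
$\|U(t_*)-v(t_*)\|\lesssim M^{b(1-\delta)/\beta}=o(M)$. After a translation and
rescaling to height one, $U$ satisfies the hypotheses of Lemma~\ref{conc} with
$R^2=N$. Hence $N\lesssim\Lambda^{2k}$. So for some $N_0$ there are no
$N_0$-plateaus of large height, and \eqref{doubling} with $\theta=0$ gives
\eqref{typeI}.

\step{4}{The constant}
Apply Lemma~\ref{reg} once more, now with $M(t)=C(T-t)^{-\beta}$ and $C$ large.
Let $w_x$ be the resulting function $U$ in similarity variables centred at
$(T,x)$, and let $E_x(\sigma)$ be its energy. The functions $w_x$, $\nabla w_x$
and $\nabla^2w_x$ are uniformly bounded, and
$\|G(\sigma)\|\lesssim e^{-\beta\delta\sigma}$. Moreover
$(T-t)^\beta\|U(t)-v(t)\|\to0$, so it suffices to prove part (3) for $U$.

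Let $\sigma_i\to\infty$ and $x_i\in\T^d$. A subsequence of
$w_{x_i}(\sigma_i+\cdot)$ converges locally uniformly, together with its
gradient, to a bounded solution of \eqref{sim} on $\R\times\R^d$ with $G=0$. By
Theorem~\ref{liou}(2) this limit does not depend on $y$. It takes values in
$[-\kappa,\kappa]$, and in $[0,\kappa]$ if $p$ is even. Put
$\mathsf E(m)=\frac\beta2m^2-\frac{m^{p+1}}{p+1}$. This function is strictly
increasing on $[0,\kappa]$. By compactness, as $\sigma\to\infty$,
\begin{equation}\label{flat}
\sup_x\big|E_x(\sigma)-\mathsf E(|w_x(\sigma,0)|)\big|\to0,\qquad\limsup m(\sigma)\le\kappa,
\end{equation}
where $m(\sigma)=\max_x|w_x(\sigma,0)|=(T-t)^\beta\|U(t)\|$. By \eqref{mono},
\begin{equation}\label{almost}
E_x(\sigma')\le E_x(\sigma)+Ce^{-2\beta\delta\sigma}\qquad(\sigma'\ge\sigma).
\end{equation}
Hence the bounded function $\max_xE_x(\sigma)$ converges. By \eqref{flat},
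$m(\sigma)$ converges as well, and its limit $m_\infty$ is positive by
\eqref{lower}.

Choose $x_i$ with $|w_{x_i}(\sigma_i,0)|=m(\sigma_i)$. The corresponding limit
$w$ satisfies $|w|\le m_\infty$ at all times, with equality at time $0$. Among
the solutions listed in Theorem~\ref{liou}(2), only $\pm\kappa$ have an absolute
value which attains a positive maximum. Therefore $m_\infty=\kappa$.

\step{5}{An explosion point}
Passing to a subsequence, we may assume that these points $x_i$ converge to some
$x_*$. For fixed $\sigma$, \eqref{almost} and \eqref{flat} give
\[
E_{x_*}(\sigma)=\lim_iE_{x_i}(\sigma)\ge\mathsf E(\kappa)-Ce^{-2\beta\delta\sigma}.
\]
By \eqref{flat}, $|w_{x_*}(\sigma,0)|\to\kappa$. By continuity the sign of
$w_{x_*}(\sigma,0)$ is eventually constant, and it is positive for even $p$. All
limits in Step 4 are independent of $y$, so $w_{x_*}(\sigma)\to\pm\kappa$ locally
uniformly. This is \eqref{profile}, and the proof of Theorem~\ref{main} is
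complete. \qed

\section{Optimality}\label{sec:opt}

If $b<\beta$, then Theorem~\ref{main}(3) shows that $\cN_0^b(s,a)=\infty$ almost
surely on the event $s<T<s+2$. So the exponent in Theorem~\ref{apriori}(1)
cannot be lowered. For odd $p$, the end point $b=\beta$ has to be excluded from
Theorem~\ref{apriori}(2).

\begin{prop}
Let $p$ be odd and let $a_n$ be given by \eqref{Qk}. Then
$\cN_0^\beta(0,a_n)\to\infty$ almost surely as $n\to\infty$.
\end{prop}

\begin{proof}
Fix $N\ge1$ and put $M=2\|a_n\|$. The interval $[0,2Nn^{-2}]$ is covered by
steps of length $\tau M^{1-p}$, and their number does not depend on $n$. The
function $a_n$ is a stationary solution of \eqref{det} with $g=0$. Iterating
\eqref{mild} with Gronwall's lemma shows that, for large $n$, the solution
exists on this interval and satisfies $\|v(t)-a_n\|\le C(N)M^{1-\delta}$. Taking
$t=Nn^{-2}$ gives $\liminf_n\cN_0^\beta(0,a_n)\ge N^\beta\|Q\|$, and $N$ was
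arbitrary.
\end{proof}

\appendix

\section{Proof of Proposition~\ref{local}}\label{app}

\subsection{The local theory}

We use the notation of \cite{Hai}. Fix an irrational $\alpha<1-\frac d2$ with
$\alpha>-2\beta$ and $p\alpha>-\frac{d+2}2$. This is possible by \eqref{sub}.
Consider the reduced regularity structure of \cite{BHZ} for \eqref{spde}, with a
noise symbol $\Xi$ of degree $\alpha-2$. Let $K$ be a non-anticipative, compactly
supported truncation of the heat kernel. We take it even in each space variable
and such that it annihilates polynomials up to a sufficiently high degree. Then
$\heat K=\delta_0-\bar K$, with $\bar K$ smooth and compactly supported.

Every tree other than $\Xi$ has degree larger than $-\frac{d+2}2$. By
\cite{CH,HS}, the BPHZ models $(\Pi^\eps,\Gamma^\eps)$ of $\rho_\eps*\xi$ have
uniformly bounded moments and converge in probability to a model
$(\Pi^0,\Gamma^0)$. All these models are stationary.

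Following \cite{DPD} and \cite[Section 5]{BCCH}, we subtract the part of the
solution which has negative degree. Define $\Psi$ and $\Theta$ by
\[
\Psi=\mathcal I\Theta,\qquad\Theta=\Xi+\cQ_{<-2}\Psi^p ,
\]
where $\cQ$ projects onto the indicated degrees. By subcriticality this
recursion determines two finite linear combinations of trees. These trees are
built from planted trees of negative degree, so the structure group fixes them.
Hence $\psi_\eps=\Pi^\eps\Psi=K*\Pi^\eps\Theta$ does not depend on the base point
and belongs locally to $C^\alpha$. Let $Z_\eps(s)$ be the norm of the model on
$[s-1,s+4]\times\T^d$ plus the supremum of $|\bar K*\Pi^\eps\Theta|$ on this set.
Then (P1) holds. Property (P2) holds because there are finitely many trees, all
kernels have compact support, and $\psi_\eps$ depends on the noise only through
$K*\rho_\eps*\xi$, where $\int K=0$.

Fix $\gamma\in((p-1)|\alpha|,2)$. The remainder equation is the fixed point
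problem
\begin{equation}\label{fp}
\begin{split}
V={}&\mathcal P\big[F(\Psi+V)-F(0)-\cQ_{<-2}\Psi^p\big]\\
&+P_{t-t_0}a+\int_{t_0}^tP_{t-r}\big(h+F(0)+\bar K*\Pi^\eps\Theta\big)(r)\,dr .
\end{split}
\end{equation}
Here $\mathcal P$ is the abstract convolution with the heat kernel over times
after $t_0$, and the second line is identified with its Taylor lift. The unknown
$V\in\cD^{\gamma,0}$ takes values in a function-like sector, and
$v=\mathcal RV=\langle V,\mathbf 1\rangle$.

For $\eps>0$, the function $\psi_\eps+v$ solves the renormalised equation
\cite[Section 5]{BCCH}. By power counting the counterterms have degree less than
$p$ in $u$ and contain at most one spatial derivative. Those with a derivative
vanish by reflection symmetry, which gives the form \eqref{ren}. Local solutions
can be concatenated, and they depend continuously on the model
\cite[Section 7.3]{Hai}. This gives (P3). It remains to track how the estimates
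for \eqref{fp} depend on the size of the data.

\subsection{Dependence on the amplitude}

Put $\ell=\tau M^{1-p}$, and let $\|\cdot\|_*$ be the norm of $\cD^{\gamma,0}$ on
$(t_0,t_0+\ell]\times\T^d$. It controls the supremum norm of $\mathcal RV$. The
constants below depend on $Z$, but not on $\tau$ or $M$.

Let $0\le i\le p-1$ and $1\le i+j\le p$. By \cite[Proposition 6.12]{Hai}, the
product $\Psi^iV_1\cdots V_j$ lies in $\cD^{\gamma+i\alpha,\,i\alpha}$, with norm
$\lesssim\prod_l\|V_l\|_*$. It takes values in a sector of regularity
$i\alpha>-2$, and $\gamma+i\alpha>0$. The short time Schauder estimate
\cite[Theorem 7.1 and Lemma 7.3]{Hai} states the following. If $\gamma'>0$, if
$\eta'\in(-2,0)$ is not an integer, and if $f\in\cD^{\gamma',\eta'}$ takes values
in a sector of regularity at least $\eta'$, then
\[
\|\mathcal Pf\|_*\lesssim\ell^{1+\eta'/2}\|f\|_{\gamma',\eta'} .
\]
We apply this with $\eta'$ slightly below $i\alpha$. Lowering the weight from
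$i\alpha$ to $\eta'$ gains a factor $\ell^{(i\alpha-\eta')/2}$, and so
\begin{equation}\label{multi}
\|\mathcal P[\Psi^iV_1\cdots V_j]\|_*\lesssim\ell^{1+i\alpha/2}\prod_{l=1}^j\|V_l\|_* .
\end{equation}
The same estimate gives $\|\mathcal P[\cQ_{>-2}\Psi^p]\|_*\lesssim1$. As
$\gamma<2$, the usual heat kernel bounds give, for bounded $a$ and $f$,
\[
\|P_{t-t_0}a\|_*\lesssim\|a\|,\qquad\Big\|\int_{t_0}^tP_{t-r}f(r)\,dr\Big\|_*\lesssim\ell\|f\| .
\]

Write the right hand side of \eqref{fp} as
\[
\mathcal P[V^p]+P_{t-t_0}a+\int_{t_0}^tP_{t-r}h(r)\,dr+\mathcal B(V).
\]
Up to terms of order one which do not depend on $V$, the map $\mathcal B$ is a
linear combination of terms $\mathcal P[\Psi^iV^j]$ with $i,j\le p-1$ and
$1\le i+j\le p$. Define $\delta$ by $2\delta=1+\frac\alpha{2\beta}\in(0,1)$. Then
\[
\ell^{1+i\alpha/2}M^{p-i}\le M^{1-2i\delta},\qquad\ell M^{p-1}\le1 .
\]
We use the first inequality for $i\ge1$ and the second for $i=0$. On a ball
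$\|V\|_*\le C_1M$, estimate \eqref{multi} then gives
\begin{equation}\label{err}
\|\mathcal B(V)\|_*\le C(C_1)M^{1-2\delta},\qquad
\|\mathcal B(V)-\mathcal B(\tilde V)\|_*\le C(C_1)M^{-2\delta}\|V-\tilde V\|_* .
\end{equation}
On the same ball $\mathcal P[V^p]$ is bounded by $C(C_1)\tau M$ and has Lipschitz
constant $C(C_1)\tau$. We choose first $C_1$ large, then $\tau$ small and then
$M_0$ large. The map \eqref{fp} is then a contraction of this ball, and its fixed
points satisfy
\[
\|V-\tilde V\|_*\lesssim\|a-\tilde a\|+M^{1-p}\|h-\tilde h\| .
\]

Finally, $V^p$ takes values in a function-like sector, so $\mathcal R(V^p)=v^p$
by \cite[Proposition 3.28]{Hai}. Applying $\mathcal R$ to \eqref{fp} gives the
identity in \eqref{mild} with $e=\mathcal R\mathcal B(V)$. The bound on $e$ and
\eqref{lip} follow from \eqref{err}, after increasing $M_0$ to absorb the
constants. From \eqref{mild} we get
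$\|v\|\le M+\tau(C_1^p+1)M+M^{1-\delta}\le2M$. \qed

\end{document}
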